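\documentclass[12pt, reqno]{amsart}
\usepackage{amsmath, amssymb, amsthm, enumitem}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem*{thma}{Stability Theorem}
\newtheorem*{thmb}{Siegel Disk Theorem}
\newtheorem*{thmc}{H\"older Rigidity Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{notn}[thm]{Notation}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\db}{\bar\partial}
\newcommand{\err}{\mathbf{e}}

\title[The Mother Hedgehog in the H\'enon Family]{The Mother Hedgehog in the Semi-Neutral H\'enon Family: Stability and H\"older Rigidity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Mother Hedgehog of a neutral quadratic polynomial survives, with its dynamics, in every sufficiently dissipative H\'enon map with the same neutral multiplier. One bound on the Jacobian works for all irrational rotation numbers, Siegel or Cremer. The conjugacy is bi-H\"older, with asymptotically optimal exponents. As an application, we show that for every Brjuno rotation number, the closed Siegel disk of the H\'enon map is conjugate to that of the polynomial.
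\end{abstract}

\maketitle

\section{Introduction}

The simplest non-linear maps with an irrationally indifferent fixed point are the \emph{neutral quadratic polynomials}
\[
P_\mu(z)=\mu z+z^2, \qquad \mu=e^{2\pi i\theta},\quad \theta\in\mathbb{R}\setminus\mathbb{Q}.
\]
In two variables, their place is taken by the \emph{semi-neutral H\'enon maps}
\[
H_{\mu,\nu}(x,y)=\big((\mu+\nu)x+x^2-\mu\nu y,\ x\big), \qquad 0<|\nu|<1 .
\]
The map $H_{\mu,\nu}$ is an automorphism of $\C^2$ with Jacobian $\mu\nu$. It fixes the origin with multipliers $\mu$ and $\nu$. As $\nu\to0$, it collapses to
\[
H_0(x,y):=(P_\mu(x),x).
\]

If $\theta$ is a Brjuno number, then both maps are linearizable at the origin. The polynomial has a Siegel disk $\Delta$. The Fatou component $\mathcal C$ of $H_{\mu,\nu}$ that contains the origin is a \emph{Siegel cylinder}: there is a biholomorphism
\[
\Phi:\D\times\C\to\mathcal C \qquad\text{with}\qquad H_{\mu,\nu}\circ\Phi(x,y)=\Phi(\mu x,\nu y)
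\]
(see \cite{BS,MNTU}). The \emph{Siegel disk} of $H_{\mu,\nu}$ is $\mathcal D:=\Phi(\D\times\{0\})$, and its boundary is $\partial\mathcal D:=\overline{\mathcal D}\setminus\mathcal D$.

The first description of $\partial\mathcal D$ was obtained in \cite{GRY}.

\begin{thm}[Gaidashev, Radu, Yampolsky]\label{gry}
If $\theta=(\sqrt5-1)/2$ and $|\nu|$ is sufficiently small, then $\partial\mathcal D$ is a Jordan curve.
\end{thm}

The proof uses the hyperbolicity of golden-mean renormalization, and extends to eventually periodic rotation numbers under a corresponding hyperbolicity hypothesis. The golden-mean curve is not smooth \cite{YY1}. Moreover, its geometry depends on the Jacobian \cite{Y}.

\begin{thm}[Yang]\label{yang}
If $\theta=(\sqrt5-1)/2$ and $|\nu_2|<|\nu_1|$ are sufficiently small, then $H_{\mu,\nu_1}$ and $H_{\mu,\nu_2}$ are not $C^1$ conjugate on the boundaries of their Siegel disks.
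\end{thm}

In fact, it is shown in \cite{Y} that a conjugacy between the renormalization arcs cannot be bi-H\"older with exponent greater than $\frac12(1+\ln|\nu_1|/\ln|\nu_2|)$. The Julia sets in this family are structurally unstable \cite{YY2}.

For a general rotation number, Firsova, Lyubich, Radu and Tanase \cite{FLRT,LRT} constructed hedgehogs of semi-neutral germs and related them to one-dimensional ones. These hedgehogs lie in a region of partial hyperbolicity, so they stay away from the critical behavior. In one variable, a hedgehog that reaches the critical point was found in \cite{DL}.

\begin{thm}[Dudko, Lyubich]\label{mother}
For every irrational $\theta$, there is a full continuum $\Lambda=\Lambda_\theta$, containing $0$ and the critical point of $P_\mu$, such that $P_\mu:\Lambda\to\Lambda$ is a homeomorphism.
\end{thm}

The set $\Lambda$ is called the \emph{Mother Hedgehog}. It contains the postcritical set, and the closed Siegel disk if there is one. Our main result is that all of $\Lambda$ persists in two dimensions, with no arithmetic condition on $\theta$. We write $\D_r:=\{|z|<r\}$.

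\begin{thma}
For every $\alpha\in(0,1)$, there are $\epsilon>0$ and $C>1$ with the following property. Let $\theta$ be any irrational number. Let $H:\D_6^2\to\C^2$ be a holomorphic map with $\|H-H_0\|_\infty<\epsilon$ that fixes the origin and has $\mu$ as a multiplier there. Then there is an embedding $h:\Lambda\to\D_6^2$ such that:
\begin{enumerate}[label=(\roman*)]
\item $H\circ h=h\circ P_\mu$ and $h(0)=0$;
\item $h$ is holomorphic in the interior of $\Lambda$;
\item $|h(z)-(z,(P_\mu|_\Lambda)^{-1}(z))|\le C\|H-H_0\|_\infty$; and
\item $C^{-1}|z-w|^{1/\alpha}\le|h(z)-h(w)|\le C|z-w|^{\alpha/2}$ for all $z,w\in\Lambda$.
\end{enumerate}
\end{thma}

The theorem applies to $H_{\mu,\nu}$ when $|\nu|<\epsilon/12$, and we call $h(\Lambda)$ the Mother Hedgehog of $H_{\mu,\nu}$. The exponents in (iv) are optimal as $\alpha\to1$ (Proposition \ref{sharp}). For rotation numbers of high type, Cheraghi \cite{C} showed that the postcritical set of $P_\mu$ is a Jordan curve, a hairy Jordan curve or a Cantor bouquet. Each of these now occurs in the H\'enon family, with the same dynamics.

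\begin{thmb}
There is $\epsilon>0$ such that for every Brjuno number $\theta$ and $0<|\nu|<\epsilon$, we have
\[
h(\Delta)=\mathcal D \qquad\text{and}\qquad h(\partial\Delta)=\partial\mathcal D .
\]
In particular, $H_{\mu,\nu}|_{\overline{\mathcal D}}$ is conjugate to $P_\mu|_{\overline\Delta}$.
\end{thmb}

Thus the topology of $\partial\mathcal D$ is entirely a one-dimensional question. The boundary $\partial\Delta$ is a Jordan curve in the cases treated in \cite{PZ,SY}. A proof for every Brjuno number is given in the recent preprint \cite{BT}, and the same statement was announced in \cite{L}. Combined with that result, our theorem extends Theorem \ref{gry} to all Brjuno numbers. We do not use the one-dimensional Jordan curve theorem of \cite{BT} in our proofs.

We also obtain a positive counterpart to Theorem \ref{yang}. Note that the upper bound quoted after that theorem tends to $1/2$ as $\nu_2\to0$.

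\begin{thmc}
For every $\alpha'<1/2$, there is $\epsilon>0$ such that for every irrational $\theta$ and $0<|\nu_1|,|\nu_2|<\epsilon$, the maps $H_{\mu,\nu_1}$ and $H_{\mu,\nu_2}$ are conjugate on their Mother Hedgehogs by a homeomorphism which is $\alpha'$-H\"older together with its inverse. If $\theta$ is a Brjuno number, then the conjugacy maps one Siegel disk biholomorphically onto the other.
\end{thmc}

The proofs use neither renormalization nor its hyperbolicity. The only deep input is the uniform quasidisk bound of Dudko and Lyubich (Theorem \ref{quasidisk}). The method is perturbative, and says nothing about Jacobians of moderate size.

\section{Motivation}

Write $P:=P_\mu$. For the degenerate map $H_0$, the conjugacy is $z\mapsto(z,P^{-1}(z))$. It has a square root singularity at the critical value. After a perturbation, one expects a singularity of size about $|\nu|^k$ at the $k$th point of the critical orbit. Precomposing with $P^\ell$ removes the first $\ell$ of these singularities. This suggests that we look for a holomorphic curve $\gamma$ and a holomorphic map $F$ of one variable such that
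\[
H\circ\gamma\approx\gamma\circ F
\]
with an error that is exponentially small in $\ell$. The map $F$ is to be quasiconformally conjugate to $P$. Both $\gamma$ and $F$ need only be holomorphic on an exponentially thin neighborhood of the hedgehog of $F$.

We improve such a pair by Newton's method. Each step has two parts.

First, we push the error forward by an iterate of $H$. Since the Jacobian is small, the error becomes almost tangent to the curve. A tangent error can be absorbed into $F$, except for poles at the precritical points. We transport these poles along the orbit to the critical point, where they disappear. This is done in Section \ref{sec:approx}.

Second, the corrected one-dimensional map must again be conjugate to $P$. It is defined only near the hedgehog, so the Straightening Theorem is not available. Instead, we realize the correction by a quasiconformal deformation, up to a smaller error. This is done in Section \ref{sec:models}.

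No small divisors appear. Every estimate loses a factor $e^{C\ell}$ with $C$ independent of $\theta$, and strong dissipation pays for these losses.

Several ingredients are borrowed. Weighing a small Jacobian against exponential losses along a slowly recurrent critical orbit goes back to Benedicks and Carleson \cite{BC}. Solving for a parameterization together with the dynamics on it is standard in KAM theory. Lemma \ref{recurrence} is a uniform version of a lemma of Denker, Przytycki and Urba\'nski \cite{DPU}. The area estimate in Lemma \ref{poincare} is the classical one for Poincar\'e series. The operator $V\mapsto V\circ F-F'V$ comes from the deformation theory of Sullivan and Lyubich.

\section{The Mother Hedgehog}\label{sec:hedgehog}

The letters $C$ and $a$ denote positive constants that are independent of $\theta$ and may change from line to line. Denote
\[
c:=-\mu/2,\qquad v:=P(c),\qquad z^*:=2c-z,\qquad \delta(z):=\min\{1,|z-c|\}.
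\]
Then
\begin{equation}\label{difference}
|P(z)-P(w)|=|z-w|\,|z^*-w| .
\end{equation}
Negative iterates of points of $\Lambda$ are always taken in $\Lambda$. The points $c_j:=P^j(c)$ for $j\in\mathbb Z$ are distinct, since $c$ is not periodic.

Let $G$ be the Green function of $\C\setminus\Lambda$ with pole at $\infty$, extended by $0$ to $\Lambda$, and let $W_r:=\{G<r\}$. We have $\Lambda\subset\overline\D_2$ and $\operatorname{diam}\Lambda\ge1/2$. The maximum principle and Beurling's estimate give
\begin{equation}\label{green}
G\circ P\le2G,\qquad G(z)\ge\log\frac{|z|}2,\qquad |G(z)-G(w)|\le C|z-w|^{1/2}.
\end{equation}
In particular, $\{G\le1\}\subset\D_6$. Note also that $P^{-1}(\D_6)\subset\D_6$.

\subsection*{Separation from the second preimage}

We say that $\theta$ is \emph{eventually golden mean} if all but finitely many of its partial quotients equal $1$.

\begin{thm}[Dudko, Lyubich]\label{quasidisk}
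There is a universal $K$ such that the following holds.
\begin{enumerate}[label=(\roman*)]
\item If $\theta$ is eventually golden mean, then $\Delta$ is a Jordan domain with $c\in\partial\Delta$, and $\Lambda=\overline\Delta$ is contained in a closed $K$-quasidisk $\hat Z\subset\C$ with $v\in\partial\hat Z$.
\item For every irrational $\theta$, there are eventually golden mean numbers $\theta_n\to\theta$ such that $\Lambda_\theta$ is the Hausdorff limit of $\Lambda_{\theta_n}$, with any bounded complementary components filled in.
\end{enumerate}
\end{thm}

See \cite[Theorems 11.1 and 11.2]{DL}. The inclusion $v\in\partial\hat Z$ comes from the construction of $\hat Z$, in which the filled fjords stay away from the critical value; see \cite[\S2.1]{DLi} and \cite[Lemma 2.3]{BT}.

\begin{lem}\label{separation}
There are $a,A>0$ such that for all $z\in\Lambda$,
\[
\dist(z^*,\Lambda)\ge a|z-c| \qquad\text{and}\qquad G(z^*)\ge a\,\delta(z)^A .
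\]
\end{lem}

\begin{proof}
We claim that if $|u-c|\le3$, then at least one of $u$ and $u^*$ satisfies
\begin{equation}\label{side}
\dist(\,\cdot\,,\Lambda)\ge a|u-c| \qquad\text{and}\qquad G(\,\cdot\,)\ge a\,\delta(u)^A .
\end{equation}
This implies the lemma, since $G=0$ on $\Lambda$. Green functions of continua converge under Hausdorff limits. Hence, by Theorem \ref{quasidisk} (ii), we may assume that $\theta$ is eventually golden mean.

Write $\hat Z$ as the image of $\overline\D$ under a $K$-quasiconformal map of $\C$ that sends $1$ to $v$. Let $J$ be the image of $[1,\infty)$. By quasisymmetry, and by Harnack's inequality along $J$, we have
\[
\dist(u,\Lambda)\ge a|u-v| \quad\text{and}\quad G(u)\ge a\min\{1,|u-v|\}^{C} \qquad\text{for } u\in J.
\]
The preimage $J'$ of $J$ is a line through $c$. It divides the plane into two sides that are exchanged by $z\mapsto z^*$. The connected set $\Lambda\setminus\{c\}$ lies on one side. Let $\Omega$ be the closure of the other. We verify \eqref{side} for $u\in\Omega$.

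Suppose $u\in J'$ and $w\in\Lambda$. By \eqref{difference}, we have $|u-w||u^*-w|\ge a|u-c|^2$. Since $|u^*-w|\le2|u-c|+|u-w|$, this gives $|u-w|\ge a|u-c|$ with a smaller $a$. A segment from a point of $\Omega$ to $\Lambda$ meets $J'$, so the first inequality in \eqref{side} holds throughout $\Omega$.

Now join $u\in\Omega$ to a point $u_1\in J'$ by an arc in $\Omega$ of the circle centered at $c$. By Harnack's inequality, $G(u)\ge aG(u_1)\ge\frac a2G(P(u_1))$. Since $|P(u_1)-v|=|u-c|^2$, the second inequality follows.
\end{proof}

\subsection*{Recurrence to the critical point}

\begin{lem}\label{recurrence}
Let $z_0,\dots,z_n$ be an orbit of $P$ in $\D_6$, and let $\delta_j:=\delta(z_j)$. The product of $\delta_0,\dots,\delta_n$, with one smallest factor omitted, is at least $15^{-n}$.
\end{lem}

\begin{proof}
We use induction on $n$, the case $n=0$ being trivial. Put $d:=\max\{\delta_0,\delta_n\}$. Suppose that some interior $\delta_i$ is at most $d$, and choose the smallest one. Multiplying the inequalities for $z_0,\dots,z_i$ and $z_i,\dots,z_n$ gives the result.

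Otherwise, $\delta_j>d$ for $0<j<n$. Put $\Pi_m:=15^md\prod_{0<j<m}\delta_j$. We must show that $\Pi_n\ge1$. If $\Pi_m\ge1$ for some $1\le m<n$, then the inequality for $z_m,\dots,z_n$ gives $\Pi_n\ge\Pi_m$.

It remains to exclude the case where $\Pi_m<1$ for all $1\le m\le n$. Let $D$ be the disk of radius $3d$ about $z_0$. We use the identity $P(z+\zeta)-P(z)=\zeta(2(z-c)+\zeta)$, together with $|z_m-c|\le7\delta_m$. By induction on $m$, the set $P^m(D)$ lies in the disk of radius $d\,\Pi_m$ about $z_m$. Since $|z_n-z_0|\le2d$, we get $P^n(D)\Subset D$. Thus $P$ has an attracting cycle. This is impossible, since a quadratic polynomial has at most one non-repelling cycle.
\end{proof}

\begin{defn}
A point $z$ is \emph{$\ell$-regular} if $\delta(P^j(z))\ge15^{-\ell}$ for $0\le j<\ell$.
\end{defn}

\begin{cor}\label{orbits}
There are constants $C$ and $L_0$ such that the following holds.
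\begin{enumerate}[label=(\roman*)]
\item If the first $2\ell$ iterates of $z$ lie in $\D_6$, then $P^j(z)$ is $\ell$-regular for some $0\le j\le\ell$.
\item For $z,w\in\Lambda$ and $n\ge1$, we have $|P^n(z)-P^n(w)|\ge C^{-n}|z-w|^2$.
\item If $k\ge1$, $P^k(z)=c$ and $G(z)<e^{-L_0k}$, then $z=c_{-k}$.
\end{enumerate}
\end{cor}

\begin{proof}
(i) Suppose $\delta(P^k(z))<15^{-\ell}$ for some $k<\ell$. By Lemma \ref{recurrence}, the point $P^{k+1}(z)$ is $\ell$-regular.

(ii) Let $z_j$ and $w_j$ be the two orbits, and let $d_j:=|z_j-w_j|$. By \eqref{difference} and Lemma \ref{separation},
\[
d_{j+1}\ge a\,d_j\max\{|z_j-c|,|w_j-c|\}.
\]
At the index omitted in Lemma \ref{recurrence}, use $d_{j+1}\ge ad_j^2/2$. At the other indices, use $d_{j+1}\ge a\,\delta(z_j)d_j$.

(iii) Suppose $z\notin\Lambda$. The last point of its orbit outside $\Lambda$ is $c_{-j}^*$ for some $1\le j\le k$. Lemma \ref{recurrence} gives $\delta(c_{-j})\ge15^{-k}$. Hence $2^kG(z)\ge G(c^*_{-j})\ge a15^{-Ak}$.
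\end{proof}

\subsection*{Sums along orbits}

\begin{lem}\label{poincare}
There is $A_0$ such that for every integer $q\ge1$ and every measurable $u\ge0$ that vanishes outside $\D_6$,
\[
\Big\|\sum_{n\ge0}(G^{A_0}u)\circ P^n\Big\|_{q}\le C_q\|u\|_{2q}.
\]
\end{lem}

\begin{proof}
For $w\notin\Lambda$, let
\[
\Sigma(w):=\sum_{n\ge0}\ \sum_{P^n(z)=w}|(P^n)'(z)|^{-2}.
\]
If $|w|=10$, then the iterated preimages of the unit disk about $w$ are disjoint and lie in $\D_{11}$. Hence $\Sigma(w)\le C$ by Koebe's theorem.

The set $\Lambda$ contains the postcritical set. So Koebe's theorem also shows that the logarithm of each term of $\Sigma$ has gradient at most $8/\dist(w,\Lambda)$. Moreover, $1/\dist(w,\Lambda)\le C|\nabla G|/G$ on $\D_{10}\setminus\Lambda$. Integrating along gradient lines of $G$, we get $\Sigma\le CG^{-A_0}$ on $\D_6\setminus\Lambda$ for some $A_0>0$.

Let $\omega$ equal $G^{A_0}$ on $\D_6$ and $0$ elsewhere. By a change of variables,
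\begin{equation}\label{L1}
\int\sum_{n\ge0}(\omega u)\circ P^n=\int\omega u\,\Sigma\le C\int_{\D_6}u .
\end{equation}
Thus $S:=\sum_n\omega\circ P^n$ is integrable, and it vanishes outside $\D_6$. Telescoping gives $S^p\le p\sum_n(\omega S^{p-1})\circ P^n$ almost everywhere. By \eqref{L1} and induction, $\int S^p\le C_p$ for all $p$. Finally, Jensen's inequality gives
\[
\Big(\sum_n(\omega u)\circ P^n\Big)^{2q}\le S^{2q-1}\sum_n(\omega u^{2q})\circ P^n .
\]
Take square roots, and apply the Cauchy--Schwarz inequality and \eqref{L1}.
\end{proof}

\section{One-Dimensional Models}\label{sec:models}

It suffices to prove the Stability Theorem for $\alpha\ge9/10$. Fix such an $\alpha$, and allow all constants to depend on it. Set
\[
\beta:=(1+\alpha)/2 \qquad\text{and}\qquad A_1:=A_0+16 .
\]
We denote the pointwise dilatation of a map $f$ by $K_f$, and its real Jacobian by $J_f$. The Cauchy and Beurling transforms are $\mathcal T$ and $\mathcal S$, so that $\db\mathcal T=\mathrm{Id}$ and $\partial\mathcal T=\mathcal S$. For the standard facts about these, see \cite{AIM}.

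\begin{notn}
Given a quasiconformal map $\psi:\C\to\C$, let
\[
F:=\psi\circ P\circ\psi^{-1},\qquad \hat G:=G\circ\psi^{-1},\qquad U_r:=\psi(W_r),\qquad \zeta_j:=\psi(c_j).
\]
The objects associated with $\tilde\psi$ carry a tilde.
\end{notn}

\begin{defn}
We call $\psi$ a \emph{model of depth $r\le1/2$ and size $\xi$} if:
\begin{enumerate}[label=(\roman*)]
\item $\psi(0)=0$, $\psi(z)=z+O(1)$ at $\infty$, $\log K_\psi\le\xi$, and $\psi$ is conformal outside $\overline\D_6$ and in the interior of $\Lambda$;
\item $F$ is holomorphic on $U_r$, and $\log K_F\le\xi\hat G^{A_1}$ almost everywhere; and
\item $F'-P'$ is $\xi$-Lipschitz on $U_r$.
\end{enumerate}
\end{defn}

We work with models of size at most a small constant $\xi_*\le1$. If $\xi_*$ is small enough, then $|\psi-\mathrm{Id}|\le1$, and on $\D_{100}$ the maps $\psi^{\pm1}$ are uniformly $\beta$-H\"older and uniformly bounded in $W^{1,66}$. By \eqref{green}, we have $F(U_t)\subset U_{2t}$ and
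\begin{equation}\label{gap}
\dist(U_t,\C\setminus U_{2t})\ge t^4/C \qquad\text{for } t\le1/2 .
\end{equation}
Choose Lipschitz functions $\chi_t:\C\to[0,1]$ that equal $1$ on $U_t$, vanish off $U_{2t}$, and satisfy $|\nabla\chi_t|\le Ct^{-4}$. Since $F'(\zeta_0)=0$, property (iii) gives
\begin{equation}\label{derivative}
C^{-1}\delta(z)^2\le|\psi(z)-\zeta_0|\le|F'(\psi(z))|\le C \qquad\text{for } z\in W_r .
\end{equation}
By Naishul's theorem \cite{N}, an indifferent multiplier is invariant under orientation-preserving topological conjugacy. Hence, for every model, $F(0)=0$ and $F'(0)=\mu$.

\begin{prop}\label{realization}
If $\xi_*$ is small enough, then there is $B$ with the following property. Let $\psi$ be a model of depth $r$ and size $\xi\le\xi_*$, and let $0<s\le r$. Let $E$ be holomorphic on $U_s$, with
\[
E(0)=E'(0)=0 \qquad\text{and}\qquad |E|\le\kappa\le s^{10B}.
\]
Then there is a model $\tilde\psi$ of depth $s/100$ and size $\xi+\kappa^{1/4}$ such that $\tilde U_{s/100}\subset U_{s/50}$, $|\tilde\psi-\psi|\le s^{-B}\kappa$, and
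\[
|\tilde F-F-E|\le s^{-B}\kappa^{3/2} \qquad\text{on } U_{s/50}.
\]
\end{prop}

\begin{proof}
We write $O_s(X)$ for a quantity bounded by $s^{-C}X$, and we choose $B$ last.

\smallskip
\emph{Step 1: Spreading by the dynamics.}
Let $\mathcal X$ be the Banach space of bounded measurable functions supported in $\{s/8\le\hat G\le1\}$, with norm
\[
\|u\|_*:=\sup|u|/\hat G^{A_0+4}.
\]
Let $F^\#\sigma:=(\sigma\circ F)\,\overline{\partial F}/\partial F$. For $u\in\mathcal X$, define
\[
\sigma:=-\sum_{n\ge0}(F^\#)^n\Big(\frac u{\partial F}\Big).
\]
We claim that
\begin{equation}\label{L8}
\|\sigma\|_8\le C\|u\|_* .
\end{equation}
Indeed, $|\partial F|^2\ge J_F$, and $G^4\le C|P'|^2$ by \eqref{green}. Hence, on $\D_6$,
\[
\frac{G^4}{|\partial F\circ\psi|}\le C|P'|\,J_\psi^{1/2}\,(J_\psi\circ P)^{-1/2}.
\]
The right side is bounded in $L^{32}(\D_6)$, because $J_\psi^{\pm1}$ are bounded in $L^{32}(\D_{42})$. Lemma \ref{poincare} gives $\|\sigma\circ\psi\|_{16}\le C\|u\|_*$, and \eqref{L8} follows by a change of variables.

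The function $\sigma$ vanishes on $\psi(\Lambda)$ and outside $\psi(\D_6)$. It satisfies
\begin{equation}\label{defect}
\partial F\cdot(F^\#\sigma-\sigma)=u .
\end{equation}

\smallskip
\emph{Step 2: The linearized equation.}
Put
\[
V:=\mathcal T\sigma-\mathcal T\sigma(0) \qquad\text{and}\qquad Y:=V\circ F-V\,\partial F .
\]
For functions in $W^{1,2}_{\rm loc}$, we have $\db(V\partial F)=\partial(V\db F)+\partial F\,\db V-\db F\,\partial V$. The chain rule and \eqref{defect} therefore give, in the sense of distributions,
\[
\db Y=u+\Theta_1+\partial\Theta_2,
\]
where
\[
\Theta_1:=\db F\cdot(\partial V\circ F+\partial V)
\qquad\text{and}\qquad
\Theta_2:=-V\,\db F .
\]
Both $\Theta_i$ vanish on $U_s$ and outside $\psi(\overline\D_6)$. At infinity, $Y$ grows at most linearly. Hence
\begin{equation}\label{Y}
Y=\mathcal Tu+\mathcal T\Theta_1+\mathcal S\Theta_2+\text{an affine function}.
\end{equation}

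We have $|\db F|\le\xi\hat G^{A_1}|\partial F|$. On $\psi(\D_6)$, the function $\partial F$ is bounded in $L^2$. Also $|\partial F|^2\le CJ_F$, so that $\|\partial F\cdot\partial V\circ F\|_2\le C\|\partial V\|_2$. Since $\|\partial V\|_2+\|V\|_\infty\le C\|\sigma\|_8$, we get
\[
\|\hat G^{-A_1}\Theta_i\|_1\le C\xi\|u\|_* \qquad\text{for } i=1,2 .
\]

For $t=2^{-k}<1$, let $T_t:=\{t\le\hat G<2t\}$, and let $T_1:=\{\hat G\ge1\}$. Only the sets $T_t$ with $t>s/2$ carry any part of $\Theta_i$. The function
\[
Z_t:=\mathcal T(\Theta_1\mathbf 1_{T_t})+\mathcal S(\Theta_2\mathbf 1_{T_t})
\]
is holomorphic on $U_t$. By \eqref{gap}, it is bounded on $U_{t/2}$ by $C\xi t^{A_1-8}\|u\|_*$. Define
\[
\mathcal Bu:=\sum_{t>s/2}Z_t\,\db\chi_{t/4}.
\]
Since $A_1-12=A_0+4$, this is a linear operator on $\mathcal X$ of norm at most $C\xi$. We choose $\xi_*$ so that this norm is at most $1/2$. Then we can solve
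\[
u+\mathcal Bu=E\,\db\chi_{s/4} \qquad\text{with}\qquad \|u\|_*=O_s(\kappa).
\]
On $U_{s/8}$, the Cauchy transforms of $Z_t\db\chi_{t/4}$ and $E\db\chi_{s/4}$ equal $Z_t$ and $E$ respectively. By \eqref{Y}, for this choice of $u$,
\begin{equation}\label{linear solution}
V\circ F-F'V=E+\text{an affine function} \qquad\text{on } U_{s/8}.
\end{equation}
Moreover, $\|\sigma\|_8$ and $\|V\|_\infty$ are $O_s(\kappa)$.

\smallskip
\emph{Step 3: Integration.}
Let $\hat\sigma$ equal $\sigma$ where $|\sigma|\le\kappa^{1/2}$, and $0$ elsewhere. Then
\[
\|\sigma-\hat\sigma\|_4^4\le\kappa^{-2}\|\sigma\|_8^8=O_s(\kappa^6).
\]
On $U_{s/8}$, we have $F^\#\sigma=\sigma$, and hence also $F^\#\hat\sigma=\hat\sigma$.

Let $\phi$ be the quasiconformal map with Beltrami coefficient $\hat\sigma$ such that $\phi(0)=0$ and $\phi(w)=w+O(1)$ at $\infty$. The equation $\db\phi=\hat\sigma+\hat\sigma\,\mathcal S\db\phi$ shows that $\|\db\phi-\sigma\|_4=O_s(\kappa^{3/2})$. Therefore
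\[
\phi=\mathrm{Id}+V+O_s(\kappa^{3/2}) \qquad\text{uniformly on } \C .
\]
Set $\tilde\psi:=\phi\circ\psi$. Then $\tilde F=\phi\circ F\circ\phi^{-1}$ is holomorphic on $\phi(U_{s/8})$, since $\hat\sigma$ is invariant there. For $w'=\phi(w)\in U_{s/32}$, we have
\begin{align*}
\tilde F(w')-F(w')&=\phi(F(w))-F(\phi(w))\\
&=V(F(w))-F'(w)V(w)+O_s(\kappa^{3/2}).
\end{align*}
The function in \eqref{linear solution} is holomorphic and is $O_s(\kappa)$, so we may replace $w$ by $w'$ in it. Thus, on $U_{s/32}$, the difference $\tilde F-F-E$ is an affine function plus $O_s(\kappa^{3/2})$. This difference vanishes to second order at $0$, by Naishul's theorem. By the Cauchy estimates, the affine function is itself $O_s(\kappa^{3/2})$.

It remains to check that $\tilde\psi$ is a model. Property (i) holds since $\log K_\phi\le3\kappa^{1/2}$, and since $\hat\sigma$ vanishes on $\psi(\Lambda)$ and outside $\psi(\D_6)$. Outside $U_{s/8}$, conjugation by $\phi$ increases $\log K_F$ by at most $6\kappa^{1/2}\le\kappa^{1/4}\hat G^{A_1}$. This gives (ii). Lastly, $\tilde F-F=O_s(\kappa)$ on $U_{s/32}$. So $\tilde F'-F'$ is $O_s(\kappa)$-Lipschitz on $U_{s/50}$, which gives (iii).
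\end{proof}

\section{Approximate Conjugacies}\label{sec:approx}

Let $H$ be as in the Stability Theorem. We may assume that $H\ne H_0$, and we define $M$ by
\[
\|H-H_0\|_\infty=e^{-30M}.
\]
On $\D_5^2$, the first two derivatives of $H$ are bounded by $C$, and
\begin{equation}\label{jacobian}
|\det DH|\le Ce^{-30M}.
\end{equation}
Fix $L:=\max\{30,2L_0\}$. Below, we choose a large constant $N$, and then require $M$ to be large in terms of $L$ and $N$. This requirement determines $\epsilon$.

\begin{defn}\label{approximate}
Let $\ell\ge30$ be an integer, and put
\[
r:=e^{-L\ell} \qquad\text{and}\qquad \eta:=e^{-M\ell}.
\]
An \emph{approximate conjugacy of level $\ell$ and size $\xi$} is a pair $(\psi,\gamma)$, where $\psi$ is a model of depth $r$ and size $\xi$, and $\gamma:U_r\to\D^2_{3+\xi}$ is a holomorphic map with $\gamma(0)=0$, such that:
\begin{enumerate}[label=(\roman*)]
\item $|H\circ\gamma-\gamma\circ F|\le\eta$ on $U_{r/2}$; and
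\item $|\gamma'(\psi(z))|\ge e^{-N\ell}$ for every $\ell$-regular $z\in W_r$.
\end{enumerate}
\end{defn}

\begin{notn}\label{lesssim}
At level $\ell$, we write $X\lesssim Y$ or $X=O(Y)$ if $|X|\le e^{C\ell}Y$, where $C$ may depend on $L$ and $N$, but not on $M$, $\ell$, $\theta$ or $H$. In particular, $X\gtrsim1$ means $X\ge e^{-C\ell}$. Since $M$ is large, any fixed positive power of $\eta$ is negligible compared to such an $X$. We also set
\[
m:=\lfloor\ell/5\rfloor\ge\ell/6 \qquad\text{and}\qquad \tilde\ell:=\ell+m .
\]
\end{notn}

\begin{prop}[Inductive step]\label{step}
Let $(\psi,\gamma)$ be an approximate conjugacy of level $\ell$ and size $\xi\le\xi_*$. Then there is an approximate conjugacy $(\tilde\psi,\tilde\gamma)$ of level $\tilde\ell$ and size $\xi+\eta^{1/5}$ such that
\[
\tilde\psi=\psi+O(\eta) \qquad\text{and}\qquad \tilde\gamma=\gamma\circ F^m+O(\eta).
\]
\end{prop}

The proof takes up the rest of this section. Let $s:=2^{-4\ell}r$, and let $Q_j:=(F^j)'$. The first $3\ell$ iterates of $F$ map $U_{128s}$ into $U_{r/2}$. By induction on $j$,
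\begin{equation}\label{shadow}
H^j\circ\gamma=\gamma\circ F^j+O(\eta) \qquad\text{on } U_{128s},\quad\text{for } 0\le j\le3\ell .
\end{equation}
By \eqref{gap}, passing from $U_{2t}$ to $U_t$ with $t\ge s$ allows us to differentiate such estimates. It also shows that these iterates of $F$ are $O(1)$-Lipschitz on $U_{64s}$. We use both facts without comment.

\subsection*{Critical passages}

\begin{lem}\label{passage}
For $t\in U_{64s}$ and $1\le k\le2\ell$, we have $|t-\zeta_{-k}|\lesssim|F^k(t)-\zeta_0|$.
\end{lem}

\begin{proof}
We may assume that $d:=|F^k(t)-\zeta_0|$ is smaller than $e^{-C\ell}$ for a large $C$. Apply Lemma \ref{recurrence} to the orbit of $\psi^{-1}(t)$ up to time $k$. By \eqref{derivative}, the last factor is less than $15^{-k}$, so it must be the omitted one. Hence $|Q_k(t)|\gtrsim1$.

By Rouch\'e's theorem, the equation $F^k=\zeta_0$ has a solution in $U_{128s}$ within distance $O(d)$ of $t$. Since $L\ge2L_0$, Corollary \ref{orbits} (iii) shows that this solution is $\zeta_{-k}$.
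\end{proof}

Define
\[
Q:=Q_{\tilde\ell}\circ F=\prod_{j=1}^{\tilde\ell}F'\circ F^j
\qquad\text{and}\qquad
\mathcal Z:=\{\zeta_{-1},\dots,\zeta_{-\tilde\ell}\}.
\]
By Lemma \ref{recurrence} and \eqref{derivative}, the product of all but one of the factors of $Q(t)$ is $\gtrsim1$. Applying Lemma \ref{passage} to the remaining factor, we get
\begin{equation}\label{Q}
|Q(t)|\gtrsim\dist(t,\mathcal Z) \qquad\text{for } t\in U_{32s}.
\end{equation}
So the zeros of $Q$ in $U_{32s}$ are exactly the points of $\mathcal Z$, and $|Q'|\gtrsim1$ at each of them.

Now let
\[
\Gamma:=H^m\circ\gamma .
\]

\begin{lem}\label{nondegenerate}
There is a constant $C_*$, independent of $N$ and $M$, such that
\[
|\Gamma'|\ge e^{-(N+C_*)\ell}|Q_{\tilde\ell}|-O(\eta) \qquad\text{on } U_{64s}.
\]
Moreover, for $t\in\psi(\Lambda)$ and $0\le j\le\tilde\ell$, we have
\begin{equation}\label{propagate}
|\Gamma'(F^j(t))|\,|Q_j(t)|\lesssim|\Gamma'(t)|+\eta .
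\end{equation}
\end{lem}

\begin{proof}
Differentiating \eqref{shadow} gives
\[
DH^j(\Gamma(t))\,\Gamma'(t)=\gamma'(F^{m+j}(t))\,Q_{m+j}(t)+O(\eta).
\]
By Corollary \ref{orbits} (i), we can choose $j\le\ell$ so that $P^{m+j}(\psi^{-1}(t))$ is $\ell$-regular. Then $|\gamma'(F^{m+j}(t))|\ge e^{-N\ell}$. Also $|Q_{m+j}|\ge C^{-\ell}|Q_{\tilde\ell}|$ and $\|DH^j\|\le C^\ell$. This proves the first statement.

If $t\in\psi(\Lambda)$, then for any $j\le\tilde\ell$, the right side of the displayed identity equals $\Gamma'(F^j(t))Q_j(t)+O(\eta)$. This proves \eqref{propagate}.
\end{proof}

\subsection*{The error is almost tangent}

Denote
\[
\err:=H\circ\Gamma-\Gamma\circ F \qquad\text{and}\qquad \tau:=\Gamma'\circ F .
\]

\begin{lem}\label{division}
There is a holomorphic function $f$ on $U_{8s}$ such that $f=O(\eta)$ and
\[
Q\,\err=f\tau+O(\eta^{5/4}) \qquad\text{on } U_{4s}.
\]
\end{lem}

\begin{proof}
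Let $\err_0:=H\circ\gamma-\gamma\circ F$. On $U_{32s}$, we have
\[
\err=DH^m(\gamma\circ F)\,\err_0+O(\eta^2)
\qquad\text{and}\qquad
\tau=DH^m(\gamma\circ F)\,\gamma'\circ F .
\]
By \eqref{jacobian}, the determinant of $DH^m$ is $O(\eta)$. Hence
\[
\err=O(\eta) \qquad\text{and}\qquad \det(\err,\tau)=O(\eta^2).
\]

Put $\rho:=\eta^{1/4}$, and consider the points of $U_{32s}$ at distance at least $\rho/2$ from $\mathcal Z$. There, $|\tau|\gtrsim|Q|\gtrsim\rho$ by \eqref{Q} and Lemma \ref{nondegenerate}. Let $f_0:=\langle\err,\tau\rangle/|\tau|^2$, using the Hermitian product. Then
\[
Qf_0=O(\eta)
\qquad\text{and}\qquad
|\err-f_0\tau|=\frac{|\det(\err,\tau)|}{|\tau|}\lesssim\frac{\eta^2}\rho ,
\]
and
\[
\db f_0=\frac{\langle\err-f_0\tau,\tau'\rangle}{|\tau|^2}=O(\eta^2/\rho^3)=O(\eta^{5/4}).
\]

Let $\chi$ be a $(2/\rho)$-Lipschitz cutoff that vanishes within distance $\rho/2$ of $\mathcal Z$, and equals $1$ beyond distance $\rho$. The Cauchy--Pompeiu formula gives
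\[
\chi\chi_{8s}Qf_0=\mathcal T(Qf_0\,\db\chi_{8s})+\mathcal T(\chi\chi_{8s}Q\,\db f_0)+\mathcal T(Qf_0\,\db\chi).
\]
Let $f$ be the first term on the right. It is $O(\eta)$, and it is holomorphic on $U_{8s}$. The second term is $O(\eta^{5/4})$. The density in the third term has $L^1$ norm $O(\eta\rho)$, and its support is at distance $\gtrsim1$ from $\partial U_{4s}$.

Thus $Qf_0=f+O(\eta^{5/4})$ on $\partial U_{4s}$. The required estimate therefore holds on $\partial U_{4s}$, and it holds inside by the maximum principle.
\end{proof}

\subsection*{Removing the poles}

\begin{lem}\label{newton}
There are holomorphic maps $\Xi:U_{8s}\to\C^2$ and $E_0:U_{2s}\to\C$, both $O(\eta)$, such that $\Xi(0)=0$ and
\begin{equation}\label{linearized}
\err+DH(\Gamma)\,\Xi-\Xi\circ F-E_0\tau=O(\eta^{5/4}) \qquad\text{on } U_{2s}.
\end{equation}
\end{lem}

\begin{proof}
For $1\le k\le\tilde\ell$, let $\lambda_k$ be the residue of $f/Q$ at $\zeta_{-k}$. By \eqref{Q} and Lemma \ref{division},
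\begin{equation}\label{residues}
\lambda_k=O(\eta) \qquad\text{and}\qquad \lambda_k\Gamma'(\zeta_{1-k})=O(\eta^{5/4}).
\end{equation}
Define
\[
p_{\tilde\ell}:=0 \qquad\text{and}\qquad p_{k-1}:=F'(\zeta_{-k})\lambda_k+F'(\zeta_{-k})^2p_k .
\]
Explicitly,
\[
p_k=\sum_{j>k}\lambda_jF'(\zeta_{-j})\,Q_{j-1-k}(\zeta_{1-j})^2 .
\]
Apply \eqref{propagate} with $t=\zeta_{1-j}$ to each term, and use \eqref{residues}. This gives
\begin{equation}\label{p}
p_k=O(\eta) \qquad\text{and}\qquad p_k\Gamma'(\zeta_{-k})=O(\eta^{5/4}).
\end{equation}

Since $F^k$ fixes $0$ and sends $\zeta_{-k}$ to $\zeta_0$, we have $|\zeta_{-k}|\gtrsim1$. Set
\[
R_k(t):=\frac1{t-\zeta_{-k}}+\frac1{\zeta_{-k}}
\qquad\text{and}\qquad
R:=\sum_{k=0}^{\tilde\ell-1}p_kR_k ,
\]
and define
\[
\Xi:=R\,\Gamma'-\sum_{k=0}^{\tilde\ell-1}p_k\Gamma'(\zeta_{-k})R_k
\qquad\text{and}\qquad
E_0:=\frac fQ+F'R-R\circ F .
\]
The map $\Xi$ has no poles and vanishes at $0$. It is $O(\eta)$ by the maximum principle.

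We check that $E_0$ has no poles in $U_{8s}$. By Lemma \ref{passage}, the only preimage of $\zeta_{1-k}$ under $F$ in $U_{8s}$ is $\zeta_{-k}$. At this point, $E_0$ has at most a simple pole, with residue
\[
\lambda_k+F'(\zeta_{-k})p_k-\frac{p_{k-1}}{F'(\zeta_{-k})}=0 .
\]
The pole of $R$ at $\zeta_0$ is cancelled by the zero of $F'$.

Now let $t\in\partial U_{2s}$, so that $\dist(t,\psi(\Lambda))\gtrsim1$. For $0\le k<\tilde\ell$, Lemma \ref{passage} gives
\[
|F(t)-\zeta_{-k}|\gtrsim|F^{k+1}(t)-\zeta_0|\gtrsim|t-\zeta_{-k-1}|\gtrsim1 .
\]
Hence, by \eqref{p}, we have $R=O(\eta)$ and $\Xi=R\,\Gamma'+O(\eta^{5/4})$ at both $t$ and $F(t)$. In particular, $E_0(t)=O(\eta)$. Moreover, at $t$ we have
\[
\err=\frac fQ\,\tau+O(\eta^{5/4})
\qquad\text{and}\qquad
DH(\Gamma)\,\Gamma'=F'\tau+\err'=F'\tau+O(\eta).
\]
Adding these estimates gives \eqref{linearized} on $\partial U_{2s}$. The maximum principle completes the proof.
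\end{proof}

\begin{proof}[Proof of Proposition \ref{step}]
Let $\tilde\gamma:=\Gamma+\Xi$. By \eqref{shadow}, we have $\tilde\gamma=\gamma\circ F^m+O(\eta)$. By \eqref{linearized} and Taylor's formula,
\begin{equation}\label{improved}
H\circ\tilde\gamma-\tilde\gamma\circ(F+E_0)=O(\eta^{5/4}) \qquad\text{on } U_{2s}.
\end{equation}

Since $|Q_{\tilde\ell}(0)|=1$, Lemma \ref{nondegenerate} gives $|\Gamma'(0)|\gtrsim1$. Evaluating \eqref{linearized} at $0$, we get $E_0(0)=O(\eta^{5/4})$. Differentiating \eqref{improved} at $0$ then gives
\[
\big(DH(0)-\mu-E_0'(0)\big)\tilde\gamma'(0)=O(\eta^{5/4}).
\]
One eigenvalue of $DH(0)$ is $\mu$, and the other is small by \eqref{jacobian}. Hence $E_0'(0)=O(\eta^{5/4})$. Therefore \eqref{improved} remains true with $E_0$ replaced by
\[
E(t):=E_0(t)-E_0(0)-E_0'(0)t .
\]

Apply Proposition \ref{realization} to $E$ with $\kappa=e^{C\ell}\eta$. This is allowed, since $s\gtrsim1$ and $M$ is large. We obtain a model $\tilde\psi=\psi+O(\eta)$ of size $\xi+\eta^{1/5}$, with
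\[
\tilde F=F+E+O(\eta^{3/2}).
\]
Since $L\ge30$, we have $\tilde r:=e^{-L\tilde\ell}\le s/100$. So $\tilde\psi$ is a model of depth $\tilde r$. Restrict $\tilde\gamma$ to $\tilde U_{\tilde r}$. It fixes $0$, and it takes values in the required bidisk. For large $M$, the error is at most
\[
e^{C\ell}\eta^{5/4}\le\eta^{6/5}\le e^{-M\tilde\ell}.
\]
This is condition (i) of Definition \ref{approximate}.

Finally, let $z\in W_{\tilde r}$ be $\tilde\ell$-regular. By Lemma \ref{recurrence} and \eqref{derivative}, we have $|Q_{\tilde\ell}(\psi(z))|\ge e^{-C'\ell}$, where $C'$ is independent of $N$ and $M$. By Lemma \ref{nondegenerate},
\[
|\tilde\gamma'(\tilde\psi(z))|\ge e^{-(N+C_*+C')\ell}-O(\eta).
\]
If $N\ge6(C_*+C'+1)$ and $M$ is large, then this is at least $e^{-N\tilde\ell}$. This is condition (ii).
\end{proof}

\section{Stability}\label{sec:stability}

\begin{proof}[Proof of the Stability Theorem]
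Let
\[
\ell_0:=30,\qquad \psi_0:=\mathrm{Id},\qquad \gamma_0:=(P^{30},P^{29}).
\]
Then $H_0\circ\gamma_0=\gamma_0\circ P$. By \eqref{green}, Lemma \ref{recurrence} and the definition of $M$, this is an approximate conjugacy of level $30$ and size $0$, provided $N\ge6$.

Proposition \ref{step} produces approximate conjugacies $(\psi_n,\gamma_n)$ of levels $\ell_{n+1}=\ell_n+\lfloor\ell_n/5\rfloor$, with errors $\eta_n:=e^{-M\ell_n}$. The induction never stops, because $\sum\eta_n^{1/5}\le\xi_*$ for large $M$. Define
\[
h_n:=\gamma_n\circ\psi_n\circ P^{-\ell_n}:\Lambda\to\C^2 .
\]
In the notation of level $\ell_n$, we have
\[
h_{n+1}=h_n+O(\eta_n) \qquad\text{and}\qquad H\circ h_n=h_n\circ P+O(\eta_n).
\]
Thus $h_n$ converges uniformly to a map $h$, and
\begin{equation}\label{rate}
h=h_n+O(\eta_n).
\end{equation}
Statement (i) follows. Each $h_n$ is holomorphic in the interior of $\Lambda$, which gives (ii). Since $h_0(z)=(z,P^{-1}(z))$ and $\eta_0=\|H-H_0\|_\infty$, statement (iii) is the case $n=0$ of \eqref{rate}.

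We prove (iv), which also shows that $h$ is an embedding. Let $z,w\in\Lambda$ and $d:=|z-w|>0$. If $d>\eta_0^{1/4}$, then $|h-h_0|\le d/4$. In this case, (iv) follows from Corollary \ref{orbits} (ii) with $n=1$.

Otherwise, choose $n$ such that $\eta_{n+1}^{1/4}<d\le\eta_n^{1/4}$, and drop the index $n$ from $\ell$, $\eta$, $\psi$ and $\gamma$. Then
\begin{equation}\label{scale}
\eta^{3/10}<d\le\eta^{1/4} \qquad\text{and}\qquad e^{C\ell}\le d^{-4C/M}.
\end{equation}
For $0\le j\le\ell$, put
\[
t_j:=\psi(P^{j-\ell}(z)) \qquad\text{and}\qquad t_j':=\psi(P^{j-\ell}(w)).
\]
By Corollary \ref{orbits} (ii) and the H\"older continuity of $\psi^{\pm1}$,
\[
d^{1/\beta}\lesssim|t_j-t_j'|\lesssim d^{\beta/2}.
\]
By \eqref{rate}, we have $\gamma(t_j)=H^j(h(z))+O(\eta)$, and similarly for $t_j'$. Taking $j=0$ gives
\[
|h(z)-h(w)|\lesssim d^{\beta/2}.
\]

For the lower bound, use Corollary \ref{orbits} (i) to choose $j$ so that $P^{j-\ell}(z)$ is $\ell$-regular. Then $|\gamma'(t_j)|\gtrsim1$. Since $|\gamma''|\lesssim1$ near $t_j$ and $|t_j-t_j'|\lesssim\eta^{1/10}$, we get
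\[
|\gamma(t_j)-\gamma(t_j')|\gtrsim|t_j-t_j'|\gtrsim d^{1/\beta}.
\]
By \eqref{scale}, the error $O(\eta)$ is negligible compared to $d^{1/\beta}$. As $H^j$ is $C^\ell$-Lipschitz on $h(\Lambda)$, we conclude that
\[
|h(z)-h(w)|\gtrsim d^{1/\beta}.
\]
Since $\beta>\alpha$, the second inequality in \eqref{scale} turns these two estimates into (iv) when $M$ is large.
\end{proof}

A H\'enon map has no critical points. Nevertheless, $h(c)$ behaves like one.

\begin{lem}\label{critical}
There are points $z_n\in\Lambda\setminus\{c\}$ and times $k_n$ such that
\[
\frac{|H^{k_n}(h(z_n))-H^{k_n}(h(c))|}{|h(z_n)-h(c)|}\to0 .
\]
\end{lem}

\begin{proof}
Since $\Lambda$ is connected, we can choose $z_n\in\Lambda$ with $|z_n-c|=d_n:=\eta_n^{1/4}$. Let $k_n:=\ell_n+1$. Then $h_n\circ P^{k_n}=\gamma_n\circ\psi_n\circ P$, and $|P(z_n)-v|=d_n^2$. By \eqref{rate}, the numerator is $O(d_n^{2\beta})$, and hence is at most $d_n^{3/2}$. The denominator is at least $C^{-1}d_n^{10/9}$.
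\end{proof}

\begin{prop}\label{sharp}
Let $h$ be any embedding of $\Lambda$ that conjugates $P$ to a H\'enon map $H$. If $h$ is $\alpha_1$-H\"older and $h^{-1}$ is $\alpha_2$-H\"older, then $\alpha_1\alpha_2\le1/2$.
\end{prop}

\begin{proof}
The map $H^{-1}$ is locally Lipschitz. So, with constants depending on $H$ and $h$,
\[
|z-c|^{1/\alpha_2}\le C_1|h(z)-h(c)|\le C_2|h(P(z))-h(v)|\le C_3|z-c|^{2\alpha_1}.
\]
Let $z\to c$ in $\Lambda$.
\end{proof}

\section{The Siegel Disk and H\"older Rigidity}

\begin{proof}[Proof of the Siegel Disk Theorem]
Let $H:=H_{\mu,\nu}$. The continuum $\Lambda$ contains $0$ and $c$, so it meets every invariant circle in $\Delta$. Since it is closed and invariant, it contains $\overline\Delta$. For $0<\rho\le1$, denote
\[
X:=h(\Lambda) \qquad\text{and}\qquad \mathcal D_\rho:=\Phi(\D_\rho\times\{0\}).
\]

The set $h(\Delta)$ is a holomorphic disk through the origin on which $H$ is conjugate to an irrational rotation. Since the Jacobian has modulus less than $1$, such a disk is transversally attracting. Thus it lies in the Fatou set, and hence in $\mathcal C$.

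We claim that $X\cap\mathcal C\subset\mathcal D$. Let $\Phi(x,y)=h(z)\in X$. Its orbit accumulates on $\Phi(x,0)$, so $\Phi(x,0)=h(w)$ for some $w\in\Lambda$. The distance between the $n$th iterates of these two points is at most a constant times $|\nu|^n$. On the other hand, by statement (iv) of the Stability Theorem and Corollary \ref{orbits} (ii), it is at least $C^{-n}|z-w|^{2/\alpha}$, where $C$ is independent of $\theta$ and $\nu$. If $|\nu|<1/C$, then $z=w$. This proves the claim.

It follows that $X\cap\mathcal C$ is a union of invariant circles of $\mathcal D$, together with the origin. It also follows that $h(\Delta)=\mathcal D_\rho$ for some $\rho\le1$. Suppose that $\rho<1$.

The set $X$ cannot contain $\mathcal D_{\rho'}$ for any $\rho'>\rho$. Otherwise, by invariance of domain, $h^{-1}(\mathcal D_{\rho'})$ would be a connected open subset of $\Lambda$ that properly contains the Fatou component $\Delta$. Hence $X$ misses the circle $\partial\mathcal D_{\rho'}$ for some $\rho'\in(\rho,1)$. By the claim, $X\cap\mathcal D_{\rho'}$ is then both open and closed in $X$. As $X$ is connected, we get $X\subset\mathcal D_{\rho'}$.

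But the iterates of $H$ are uniformly bi-Lipschitz on $\overline{\mathcal D_{\rho'}}$. This contradicts Lemma \ref{critical}. Therefore $h(\Delta)=\mathcal D$. Since $h$ is an embedding of a compact set, we also have $h(\partial\Delta)=\partial\mathcal D$.
\end{proof}

\begin{proof}[Proof of the H\"older Rigidity Theorem]
Choose $\alpha\in[9/10,1)$ with $\alpha^2/2\ge\alpha'$. Let $h^{(1)}$ and $h^{(2)}$ be the embeddings given by the Stability Theorem for $H_{\mu,\nu_1}$ and $H_{\mu,\nu_2}$. By statement (iv), the conjugacy $h^{(2)}\circ(h^{(1)})^{-1}$ and its inverse are H\"older with exponent $\alpha^2/2$. If $\theta$ is a Brjuno number, then the preceding proof shows that each $h^{(i)}$ maps $\Delta$ biholomorphically onto the corresponding Siegel disk.
\end{proof}

\begin{thebibliography}{MNTU}

\bibitem[AIM]{AIM} K. Astala, T. Iwaniec, G. Martin, \emph{Elliptic partial differential equations and quasiconformal mappings in the plane}, Princeton Univ. Press, 2009.

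\bibitem[BC]{BC} M. Benedicks, L. Carleson, \emph{The dynamics of the H\'enon map}, Ann. of Math. 133 (1991).

\bibitem[BS]{BS} E. Bedford, J. Smillie, \emph{Polynomial diffeomorphisms of $\C^2$. II. Stable manifolds and recurrence}, J. Amer. Math. Soc. 4 (1991).

\bibitem[BT]{BT} Y. K. Bian, S. Y. Tan, \emph{Jordan boundaries and radial derivative estimates for quadratic Siegel disks}, arXiv:2612.46913.

\bibitem[C]{C} D. Cheraghi, \emph{Topology of irrationally indifferent attractors}, Ann. Sci. \'Ec. Norm. Sup\'er. (2025).

\bibitem[DL]{DL} D. Dudko, M. Lyubich, \emph{Uniform a priori bounds for neutral renormalization}, arXiv:2210.09280.

\bibitem[DLi]{DLi} D. Dudko, W. R. Lim, \emph{Uniform bounds for bubbles of neutral quadratic polynomials}, arXiv:2609.15500.

\bibitem[DPU]{DPU} M. Denker, F. Przytycki, M. Urba\'nski, \emph{On the transfer operator for rational functions on the Riemann sphere}, Ergodic Theory Dynam. Systems 16 (1996).

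\bibitem[FLRT]{FLRT} T. Firsova, M. Lyubich, R. Radu, R. Tanase, \emph{Hedgehogs for neutral dissipative germs of holomorphic diffeomorphisms of $(\C^2,0)$}, Ast\'erisque 416 (2020).

\bibitem[GRY]{GRY} D. Gaidashev, R. Radu, M. Yampolsky, \emph{Renormalization and Siegel disks for complex H\'enon maps}, J. Eur. Math. Soc. 23 (2021), 1053--1073.

\bibitem[L]{L} W. R. Lim, \emph{Lebesgue measure of the postcritical set of neutral quadratic polynomials}, arXiv:2609.35563.

\bibitem[LRT]{LRT} M. Lyubich, R. Radu, R. Tanase, \emph{Hedgehogs in higher dimensions and their applications}, arXiv:1611.09840.

\bibitem[MNTU]{MNTU} S. Morosawa, Y. Nishimura, M. Taniguchi, T. Ueda, \emph{Holomorphic dynamics}, Cambridge Univ. Press, 2000.

\bibitem[N]{N} V. A. Naishul, \emph{Topological invariants of analytic and area-preserving mappings and their application to analytic differential equations in $\C^2$ and $\C P^2$}, Trans. Moscow Math. Soc. (1983).

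\bibitem[PZ]{PZ} C. L. Petersen, S. Zakeri, \emph{On the Julia set of a typical quadratic polynomial with a Siegel disk}, Ann. of Math. 159 (2004).

\bibitem[SY]{SY} M. Shishikura, F. Yang, \emph{The high type quadratic Siegel disks are Jordan domains}, J. Eur. Math. Soc. (2024).

\bibitem[Y]{Y} J. Yang, \emph{Renormalization in the golden-mean semi-Siegel H\'enon family: universality and non-rigidity}, arXiv:1707.04997.

\bibitem[YY1]{YY1} M. Yampolsky, J. Yang, \emph{The boundaries of golden-mean Siegel disks in the complex quadratic H\'enon family are not smooth}, arXiv:1609.02600.

\bibitem[YY2]{YY2} M. Yampolsky, J. Yang, \emph{Structural instability of semi-Siegel H\'enon maps}, arXiv:1908.06465.

\end{thebibliography}

\end{document}
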